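\documentclass[a4paper,leqno,12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cH}{\mathcal H}
\newcommand{\cD}{\mathcal D}
\newcommand{\cP}{\mathcal P}
\newcommand{\cW}{\mathcal W}
\newcommand{\act}{\curvearrowright}
\newcommand{\veps}{\varepsilon}
\newcommand{\ol}{\overline}
\newcommand{\dimnuc}{\dim_{\mathrm{nuc}}}
\newcommand{\Cred}{C^*_{\mathrm{red}}}
\DeclareMathOperator{\dad}{dad}
\DeclareMathOperator{\asdim}{asdim}
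\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Prob}{Prob}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\begin{center}
\textbf{\Large Free amenable actions of Lie groups and nuclear dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textbf{Abstract}. We prove that the crossed product of a free amenable action of a connected Lie group on a second countable locally compact space $X$ has nuclear dimension at most $\dim X$. Finiteness was known for groups of polynomial growth, with a bound exponential in the degree of growth and quadratic in $\dim X$. It follows that for free actions of connected Lie groups on finite dimensional spaces, the reduced crossed product has finite nuclear dimension as soon as it is nuclear. The proof also covers polycyclic groups and discrete subgroups of connected Lie groups, and it applies to C*-algebras of aperiodic point sets.

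\section{Introduction}

Finite nuclear dimension, a notion due to Winter and Zacharias \cite{WZ10}, is the regularity hypothesis in the classification of simple nuclear C*-algebras. A simple, separable, unital, non-elementary C*-algebra is called classifiable if it has finite nuclear dimension and satisfies the UCT. Beyond the simple case, one would like to bound the nuclear dimension of a crossed product $C_0(X)\rtimes G$ in terms of the geometry of $X$ and $G$.

For finitely generated groups of polynomial growth acting on finite dimensional spaces, such bounds were obtained in \cite{SWZ19} for free actions and in \cite{HW23} for arbitrary ones. On zero-dimensional spaces more is known, through the dynamic asymptotic dimension of Guentner, Willett and Yu \cite{GWY17}. It is finite for free actions of polycyclic and certain other solvable groups \cite{CJMST23}, and for principal ample groupoids of polynomial growth \cite{AB26}. In the minimal case one can also approach classifiability through comparison, where there has been much recent progress for discrete groups and ample groupoids \cite{GL26,ET26}.

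For connected groups, the first results concern flows \cite{HSWW17,HW21}. Enstad, Favre and Raum \cite{EFR23} then proved
\begin{equation}\label{eq:EFR}
\dimnuc(C_0(X)\rtimes G)\le 11^{\mathrm d(G)}(\dim X+1)^2-1
\end{equation}
for free actions, on second countable spaces, of connected Lie groups with polynomial growth of degree $\mathrm d(G)$. Their work has since been connected with Rokhlin dimension \cite{CFW26}. To our knowledge it remains the most general result for free actions of connected groups. It does not apply to the $ax+b$ group, nor to any other group of exponential growth.

Our main theorem removes the growth assumption and replaces the right-hand side of \eqref{eq:EFR} by $\dim X$. The group need not even be amenable, as long as the action is.

\begin{theorem}\label{thm:main}
Let $G$ be a connected Lie group with maximal compact subgroup $G_c$, and let $G\act X$ be a free amenable action on a second countable locally compact space. Then
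\[
\dimnuc(C_0(X)\rtimes G)\le \dim X-\dim G_c .
\]
In particular, this holds for every free action of a connected amenable Lie group.
\end{theorem}

Equality holds when $G$ is compact, and also for the translation flow on a solenoid. The amenability hypothesis cannot be weakened.

\begin{corollary}\label{cor:iff}
For a free action of a connected Lie group on a second countable, finite dimensional, locally compact space, the following are equivalent: the action is amenable; $C_0(X)\rtimes_{\mathrm{red}}G$ is nuclear; $C_0(X)\rtimes_{\mathrm{red}}G$ has finite nuclear dimension.
\end{corollary}

We deduce Theorem~\ref{thm:main} from a statement that allows disconnected groups. Here $\dad$ denotes dynamic asymptotic dimension and $\asdim$ denotes asymptotic dimension.

\begin{theorem}\label{thm:general}
Let $G$ be a closed subgroup of a Lie group whose group of connected components is virtually polycyclic. Let $G\act X$ be a free amenable action on a second countable, finite dimensional, locally compact space. Then $\dad(G\act X)\le\asdim G<\infty$, with $\dad(G\act X)=\asdim G$ if $X$ is compact, and
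\[
\dimnuc(C_0(X)\rtimes G)\le \dim X-\dim G+\asdim G .
\]
\end{theorem}

For a free action of a virtually polycyclic group of Hirsch length $h$, the bound is $\dim X+h$. The theorem also applies to every free amenable action of $\mathrm{SL}(n,\ZZ)$ on a finite dimensional space. Minimality is never assumed, but freeness is essential to our method, so we do not recover the non-free results of \cite{HW21,HW23}. An application to point sets is given in Section~\ref{sec:points}.

The proof starts from local slices and a packing argument, as in \cite{KR17,EFR23}. Three further ingredients are needed.
\begin{itemize}
\item Given a compactly generated abelian normal subgroup $N$, we replace the possibly non-Hausdorff quotient $X/N$ by a compact, finite dimensional, free $G/N$-space built from asymptotically $N$-invariant functions. This allows an induction along a normal series (Section~\ref{sec:amenable}). The construction is modelled on the Higson corona and its dimension bound \cite{DKU98}. The idea of using packing estimates that survive conjugation comes from \cite{CJMST23}.
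\item For non-amenable groups, we stratify the probability measures on a projective space and reduce to subgroups of smaller dimension (Section~\ref{sec:general}). This is a topological counterpart of arguments of Furstenberg and Zimmer; see \cite[Section 3.2]{Zim84}.
\item For principal \'etale groupoids with dynamic asymptotic dimension $d$ and $m$-dimensional unit space, \cite{GWY17} bounds the nuclear dimension by $(d+1)(m+1)-1$. We obtain $d+m$ (Section~\ref{sec:nuclear}). The proof combines an induction on orbit size, as in \cite{Win04}, with general position arguments, as in \cite{Lin95,Sza15}. For minimal circle homeomorphisms, three-coloured approximations by towers were recently constructed in \cite{LW26}.
\end{itemize}
To pass from finiteness to the bound $\asdim G$ we prove Theorem~\ref{thm:rigid}. It extends to Lie groups a theorem of Pilgrim \cite{Pil23} for countable groups, whose zero-dimensional case is in \cite{CJMST23}.

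\section{Preliminaries}

Unless stated otherwise, groups and spaces are second countable, locally compact and Hausdorff, and $X$ is non-empty. Lie groups may be disconnected or discrete. A \emph{scale} in a group is a compact symmetric identity neighbourhood.

\subsection{Dimension theory}

We use the subspace, countable sum, decomposition and separation theorems for separable metrisable spaces \cite[Chapter 1]{Eng78}. A compact metric space of dimension at most $n$ is covered by $n+1$ finite families, each consisting of arbitrarily small, pairwise disjoint compact sets. By Hurewicz's product theorem \cite{Hur35}, $\dim(S\times\RR^k)=\dim S+k$ for every non-empty locally compact $S$.

\begin{lemma}\label{lem:generic}
Let $S$ be finite dimensional and let $E_1,\dots,E_r\subseteq S$ be $\sigma$-compact. For $C\subseteq W\subseteq S$ with $C$ compact and $W$ open, there is a relatively compact open set $V$ with $C\subseteq V\subseteq\ol V\subseteq W$ and $\dim(\partial V\cap E_i)\le\dim E_i-1$ for all non-empty $E_i$.
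\end{lemma}

\begin{proof}
A space of dimension $k\ge1$ has an $F_\sigma$ subset of dimension at most $k-1$ with zero-dimensional complement, namely the union of the boundaries of a suitable countable base. Iterating, we find a zero-dimensional $\sigma$-compact set $E_i'\subseteq E_i$ with $\dim(E_i\setminus E_i')\le\dim E_i-1$. The union of the $E_i'$ is zero-dimensional, so by the separation theorem $\partial V$ can be chosen to avoid it.
\end{proof}

\subsection{Nuclear dimension, groupoids and amenability}

A C*-algebra has nuclear dimension at most $n$ if its identity map is a point-norm limit of maps $\Psi\circ\Phi$ of the following form: $\Phi$ is a completely positive contraction into a finite dimensional algebra $F^{(0)}\oplus\dots\oplus F^{(n)}$, and $\Psi$ is a completely positive order zero contraction on each $F^{(i)}$. For separable algebras, nuclear dimension is Morita invariant \cite{WZ10}.

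We view a principal \'etale groupoid $\cS$ as an equivalence relation on its unit space $S$, and write $[E]$ for the saturation of $E\subseteq S$. Since $\cS$ is a countable union of open bisections, the saturation of a $\sigma$-compact set is $\sigma$-compact of the same dimension, and the saturation of a meagre set is meagre.

An action $G\act X$ is \emph{amenable} if there are weak-* continuous maps $\mu_j\colon X\to\Prob(G)$ with $\|\mu_j(gx)-g\mu_j(x)\|\to0$ uniformly on compact subsets of $G\times X$ \cite{AD02}. Its full and reduced crossed products then agree. Amenability is invariant under equivalence of groupoids \cite{ADR00}. Hence it passes to induced actions and to restrictions to closed subgroups.

\subsection{Asymptotic dimension}

Let $G\act X$ be an action and $K$ a scale. A \emph{$K$-path} of length $p$ in $F\subseteq X$ is a tuple $(x;g_0,\dots,g_p)$ with $g_0=e$, $g_ig_{i-1}^{-1}\in K$ and $g_ix\in F$ for all $i$. Its \emph{displacement} is $g_p$. The set $F$ is \emph{$(K,L)$-bounded} if all $K$-paths in $F$ have displacement in $L$. It is \emph{$K$-bounded} if this holds for some relatively compact $L$. A set $P\subseteq G$ is \emph{$K$-separated} if $g'g^{-1}\notin K$ for all distinct $g,g'\in P$.

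\begin{lemma}\label{lem:paths}
Let $K$ be a scale and let $L\ni e$ be relatively compact.
\begin{enumerate}
\item There is $p(K,L)$ such that every $K$-path with all $g_i\in L$ can be shortened to length at most $p(K,L)$ by deleting intermediate terms. Consequently, a set that is not $(K,L)$-bounded contains a $K$-path of length at most $p(K,KL)$ with displacement outside $L$.
\item Every compact $K$-bounded set has a $K$-bounded neighbourhood.
\item If $L,L'$ are scales, $F$ is $(K,L)$-bounded and $F'$ is $(KLK,L')$-bounded, then $F\cup F'$ is $(K,LKL'KL)$-bounded.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In a shortest subpath with the same endpoints, the terms of even index form a $K$-separated subset of $L$. Such sets have bounded size. For the consequence, cut a path at its first term outside $L$.

(2) Let $F$ be compact and $(K,L)$-bounded with $L$ open. If no neighbourhood is $(K,L)$-bounded, then (1) gives paths of a fixed length, in arbitrarily small neighbourhoods, with displacement outside $L$. A subsequential limit is such a path in $F$, which is impossible.

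(3) The visits to $F'$ of a $K$-path in $F\cup F'$ form a $KLK$-path. The portions before the first visit and after the last visit have displacements in $KL$ and $LK$.
\end{proof}

\begin{definition}
The \emph{dynamic asymptotic dimension} $\dad(G\act X)$ is the least $d$ such that, for every scale $K$, every compact subset of $X$ is covered by $d+1$ compact $K$-bounded sets. The \emph{asymptotic dimension} $\asdim G$ is the least $d$ such that, for every scale $K$, the group $G$ is covered by $d+1$ closed sets that are $K$-bounded for left translation.
\end{definition}

By Lemma~\ref{lem:paths}(2), open sets may be used in the first definition, so it agrees with \cite{GWY17} for discrete groups. If $E$ is $K^{2r+1}$-bounded, then $K^rE$ is $K$-bounded. Thus closedness is immaterial in the second definition, and we recover Gromov's notion. Asymptotic dimension does not increase on passing to closed subgroups. For a connected Lie group,
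\begin{equation}\label{eq:asdim}
\asdim G=\dim G-\dim G_c
\end{equation}
by a theorem of Carlsson and Goldfarb, and for a virtually polycyclic group it is the Hirsch length; see \cite{BD08}.

Let $\cP$ be the class of Lie groups $G$ such that $G/G^0$ is virtually polycyclic. It is closed under quotients. Its members have finite asymptotic dimension, by the following standard argument. Given a scale $K$, cover $G/G^0$ by $\asdim(G/G^0)+1$ sets that are bounded for the image of $K$. There is a finite set $L\subseteq G$, mapping injectively to $G/G^0$, such that the preimage of each path component of these sets lies in a set $LG^0g$. On this preimage, the $G^0$-coordinate turns $K$-paths into $(L^{-1}KL\cap G^0)$-paths. So we can subdivide further by pulling back a cover of $G^0$.

\section{Transversals and markers}\label{sec:transversals}

In this section a Lie group $G$ acts freely on a finite dimensional space $X$.

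\subsection{Existence of transversals}

\begin{definition}
A \emph{transversal} is a space $S$ with a continuous map $\iota\colon S\to X$ such that $(g,s)\mapsto g\iota(s)$ is a local homeomorphism $G\times S\to X$, and $V\iota(S)=X$ for every identity neighbourhood $V$. For $R\subseteq G$, a set $O\subseteq S$ is \emph{$R$-separated} if $s,t\in O$ and $\iota(t)\in R\iota(s)$ imply $s=t$.
\end{definition}

By freeness, if $O$ is $C^{-1}C$-separated then $C\times O\to X$ is injective. The next result is a variant of the slice theorems in \cite[Section 3]{EFR23}, valid for all Lie groups.

\begin{proposition}
There is a transversal $S$. It satisfies $\dim S=\dim X-\dim G$, and for every compact $R\subseteq G$ each point of $S$ has an $R$-separated neighbourhood.
\end{proposition}

\begin{proof}
Fix $x_0\in X$. By freeness and Tietze's theorem, there is $f_0\in C_c(X,\mathfrak g)$ with $f_0(gx_0)=\log g$ for $g$ near $e$. Put $f(x)=\int\phi(h)f_0(hx)\,dh$, where $dh$ is a right Haar measure and $\phi$ is a smooth probability density concentrated near $e$. Then $f(gx)$ is smooth in $g$, with derivatives jointly continuous in $(g,x)$. If $\phi$ is sufficiently concentrated, the derivative of $g\mapsto f(gx_0)$ at $e$ is invertible.

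By the implicit function theorem with parameters, there are open neighbourhoods $U$ of $e$ and $X_0$ of $x_0$ such that each $x\in X_0$ has a unique $\tau(x)\in U$ with $f(\tau(x)x)=f(x_0)$, and $\tau$ is continuous. Put $S_0=\{x\in X_0\mid f(x)=f(x_0)\}$. Near each point of $\{e\}\times S_0$, the map $G\times S_0\to X$ has the local inverse $x\mapsto(\tau(x)^{-1},\tau(x)x)$. By translation it is a local homeomorphism everywhere. For each $V$ in a countable base of open identity neighbourhoods, countably many sets $VS_0$ cover $X$. Let $S$ be the disjoint union of all the sets $S_0$ so chosen.

The dimension formula follows from Hurewicz's theorem. For the last claim, suppose that $s_i,t_i\to s$ and $\iota(t_i)=g_i\iota(s_i)$ with $g_i\in R$. Freeness forces $g_i\to e$, and local injectivity gives $s_i=t_i$ eventually.
\end{proof}

Fix a transversal and put $m=\dim S$. The groupoid
\begin{equation}\label{eq:groupoid}
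\cS=\{(t,g,s)\in S\times G\times S\mid \iota(t)=g\iota(s)\}
\end{equation}
is principal. It is \'etale, because its range map is a pullback of $G\times S\to X$. The space $G\times S$ implements an equivalence between $G\ltimes X$ and $\cS$. Hence $C_0(X)\rtimes_{\mathrm{red}}G$ is Morita equivalent to $\Cred(\cS)$ \cite{SW12}.

\subsection{Markers}

\begin{lemma}\label{lem:zero}
The space $S$ is the union of $m+1$ dense, saturated, zero-dimensional sets.
\end{lemma}

\begin{proof}
Using Lemma~\ref{lem:generic}, choose successively countable bases $\mathcal B_0,\dots,\mathcal B_m$ of relatively compact open sets such that the sets $\Xi_i=\bigcup_{V\in\mathcal B_i}[\partial V]$ satisfy $\dim(\Xi_0\cap\dots\cap\Xi_i)\le m-i-1$. This is possible since $[\partial V]\cap E=[\partial V\cap E]$ for saturated $E$. The sets $S\setminus\Xi_i$ are saturated and zero-dimensional, and they cover $S$. They are dense by Baire's theorem.
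\end{proof}

\begin{proposition}\label{prop:markers}
Let $B\subseteq R$ be scales such that $R^4$ has no $B$-separated subset with $D$ elements. Let $A\subseteq X$ be compact and let $\mathcal V$ be an open cover of $S$. Then there are $(m+1)D$ compact $R$-separated sets $O_c\subseteq S$ such that the interiors of the sets $B^3\iota(O_c)$ cover $A$. Moreover, each $O_c$ is a finite disjoint union of compact sets, each contained in a member of $\mathcal V$.
\end{proposition}

\begin{proof}
Choose a compact set $T\subseteq S$ with $A\subseteq B^\circ\iota(T)$, and put $R'=BRB$. Let $Z$ be one of the sets from Lemma~\ref{lem:zero}. For $E\subseteq Z$ and $C\subseteq G$ write $C[E]=\iota^{-1}(C\iota(E))\subseteq Z$. Suppose that $C$ is compact and that $E$ is clopen in $Z$ and relatively compact in $S$. Then $C[E]=C[\ol E]\cap Z$ is closed in $Z$, while $(B^\circ C)[E]$ is open in $Z$. So we can choose a set $C^+[E]$, clopen in $Z$, with
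\[
C[E]\subseteq C^+[E]\subseteq (BC)[E].
\]

Cover $T$ by relatively compact, open, $R'$-separated sets $V_1,\dots,V_r$ that refine $\mathcal V$ and whose boundaries miss $Z$. Define recursively
\[
E_a=(V_a\cap Z)\setminus B^+[E_1\cup\dots\cup E_{a-1}].
\]
These sets are disjoint and clopen in $Z$. Their union $E$ is $B$-separated, and $T\cap Z\subseteq B^2[E]$.

Next we split each $E_a$ into clopen sets $E_a^1,\dots,E_a^D$, again recursively. A point $t\in E_a$ is put into $E_a^c$ for the least $c$ with $t\notin R'^+[E_1^c\cup\dots\cup E_{a-1}^c]$. If there were no such $c$, there would be distinct $s_1,\dots,s_D\in E$ with $\iota(s_c)=g_c\iota(t)$ and $g_c\in R'B\subseteq R^4$. The $g_c$ would then be $B$-separated, contrary to the hypothesis. By construction, each set $\bigcup_aE_a^c$ is $R'$-separated.

Choose open sets $U_a^c\subseteq V_a$ with $U_a^c\cap Z=E_a^c$. They are pairwise disjoint because $Z$ is dense. Each $U^c=\bigcup_aU_a^c$ is $R$-separated. Indeed, suppose $(t,g,s)\in\cS$ with $g\in R$ and distinct $s,t\in U^c$. Since $\cS$ is \'etale and $Z$ is dense and saturated, there is a nearby element $(t',g',s')$ with $g'\in R'$ and distinct $s',t'\in U^c\cap Z$, a contradiction.

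As $Z$ runs through the $m+1$ sets of Lemma~\ref{lem:zero}, the open sets $B^\circ B^2\iota(U^c)$ cover $A$. They still do so after each $U_a^c$ is replaced by a large enough open subset with compact closure in $U_a^c$. The unions of these closures are the required sets.
\end{proof}

\section{Long covers and dynamic asymptotic dimension}

\subsection{Permanence properties}

No freeness is assumed in this subsection.

\begin{lemma}\label{lem:functions}
Suppose $\dad(G\act X)\le d$. For every scale $K$, compact $A\subseteq X$ and $\eta>0$, there are $f_0,\dots,f_d\in C_c(X,[0,1])$ with $K$-bounded supports such that $\max_lf_l=1$ on $A$ and $|f_l(gx)-f_l(x)|<\eta$ for all $g\in K$, $x\in X$.
\end{lemma}

\begin{proof}
Take $r>1/\eta$ and $u_l\in C_c(X,[0,1])$ with $K^{2r+1}$-bounded supports and $\max_lu_l=1$ on $A$. Put $f_l(x)=\frac1r\sum_{i=0}^{r-1}\max_{g\in K^i}u_l(gx)$. This function is supported in $K^r\supp u_l$. Shifting the summation index gives $f_l(gx)\le f_l(x)+1/r$ for $g\in K$.
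\end{proof}

\begin{proposition}\label{prop:perm}
Let $G\act X$ be an action.
\begin{enumerate}
\item[(a)] If there is a continuous equivariant map $X\to Y$, then $\dad(G\act X)\le\dad(G\act Y)$.
\item[(b)] If $U\subseteq X$ is open and invariant, then $\dad(G\act X)$ is at most the maximum of $\dad(G\act U)$ and $\dad(G\act X\setminus U)$.
\item[(c)] If $H\le G$ is closed, then $\dad(G\act X\times G/H)\le\dad(H\act X)$.
\item[(d)] If $H\le G$ is open of finite index and $\dad(H\act X)<\infty$, then $\dad(G\act X)<\infty$.
\item[(e)] If $q\colon X\to\RR^n$ is continuous and invariant, and $\dad(G\act q^{-1}(t))\le d$ for all $t$, then $\dad(G\act X)<(n+1)(d+1)$.
\item[(f)] If $G\act X$ is amenable and $M$ is a non-empty compact $G$-space, then $\dad(G\act X)\le\dad(G\act X\times\Prob(M))$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix a scale $K$ and a compact set $A$ to be covered. For (a), take preimages.

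(b) Let $d$ be the maximum. By Lemma~\ref{lem:paths}(2), $A\setminus U$ is covered by $d+1$ open subsets of $X$ that are $(K,L)$-bounded for some scale $L$. The rest of $A$ is a compact subset of $U$, so it is covered by $d+1$ open $KLK$-bounded sets. Take unions in pairs and apply Lemma~\ref{lem:paths}(3).

(c) Choose compact sets $A'\subseteq X$ and $C\subseteq G$ with $A\subseteq A'\times CH/H$. Put $K'=C^{-1}KC\cap H$, and cover $C^{-1}A'$ by compact $K'$-bounded sets $F_l$. The compact sets $\{(cy,cH)\mid c\in C,\ y\in F_l\}$ cover $A$. A step $k\in K$ from $(cy,cH)$ to $(c'y',c'H)$ yields the step $c'^{-1}kc\in K'$ from $y$ to $y'$. So these sets are $K$-bounded.

(d) Let $T\ni e$ be a set of representatives of $H\backslash G$. Put $K'=TKT^{-1}\cap H$ and $\eta=1/(|T|+2)$. Take functions $f_l$ from Lemma~\ref{lem:functions} for $H\act X$, $K'$, $A$ and $\eta$. For $1\le a\le|T|+1$, let $F_{l,a}$ be the set of $x\in A$ such that none of the values $f_l(tx)$, $t\in T$, lies in $(a\eta,(a+1)\eta)$ and at least one is $\ge(a+1)\eta$. These compact sets cover $A$ by the pigeonhole principle.

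Given a $K$-path $(x;g_0,\dots,g_p)$ in $F_{l,a}$, choose $t_0\in T$ with $f_l(t_0x)\ge(a+1)\eta$, and then $t_i\in T$ with $t_ig_it_0^{-1}\in H$. The points $t_ig_ix$ form a $K'$-path, along which $f_l$ cannot cross the omitted interval. This path therefore stays in $\supp f_l$, and $t_pg_pt_0^{-1}$ lies in a fixed compact set.

(e) By Lemma~\ref{lem:paths}(2) and compactness, each $t\in q(A)$ has a neighbourhood $U_t$ such that $A\cap q^{-1}(U_t)$ is covered by $d+1$ compact $K$-bounded sets. Cover $q(A)$ by $n+1$ finite families of disjoint compact sets, each contained in some $U_t$. As $q$ is constant along paths, the covers belonging to one family can be merged into $d+1$ compact $K$-bounded sets.

(f) Push the measures $\mu_j(x)$ forward along an orbit map $G\to M$. This gives continuous maps $\zeta_j\colon X\to\Prob(M)$ with $\|\zeta_j(gx)-g\zeta_j(x)\|\to0$ uniformly on compact sets. Cover $A\times\Prob(M)$ by compact $(K,L)$-bounded sets $F_l$, where $L\ni e$ is open and relatively compact. The compact sets $F_{l,j}=\{x\in A\mid(x,\zeta_j(x))\in F_l\}$ cover $A$ for each $j$.

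Suppose that $F_{l,j}$ fails to be $(K,L)$-bounded for infinitely many $j$. By Lemma~\ref{lem:paths}(1), it contains paths $(x_j;g_{0,j},\dots,g_{p,j})$ of a fixed length with $g_{p,j}\notin L$. Along a subsequence, $x_j\to x$, $\zeta_j(x_j)\to z$ and $g_{i,j}\to g_i$. Then $\zeta_j(g_{i,j}x_j)\to g_iz$. So $((x,z);g_0,\dots,g_p)$ is a $K$-path in $F_l$ with $g_p\notin L$, a contradiction.
\end{proof}

\subsection{Reducing the number of colours}

For $C\subseteq G$, call a compact set $F\subseteq X$ \emph{$C$-trivial} if there is a continuous map $\sigma\colon F\to G$ with $\sigma(gx)=g\sigma(x)$ whenever $g\in C$ and $x,gx\in F$. The next lemma is a quantitative form of the finite union theorem for asymptotic dimension; compare \cite{BD08,CJMST23}.

\begin{lemma}\label{lem:gluing}
Suppose $d=\asdim G<\infty$. For every scale $K$ and every $D\ge1$, there are a scale $R$ and an integer $p$ with the following property. Let $\Sigma\subseteq G$, and let $F\subseteq X$ be a union of $D$ compact $(R\cap\Sigma)$-trivial sets. If all $K$-paths in $F$ of length at most $p$ have displacement in $\Sigma$, then $F$ is the union of $d+1$ compact $K$-bounded sets.
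\end{lemma}

\begin{proof}
Put $L_0=\{e\}$. For $i=1,\dots,D$, put $K_i=KL_{i-1}K$ and cover $G$ by closed sets $E_i^0,\dots,E_i^d$ that are $(K_i,L_i')$-bounded for a scale $L_i'$. Then put $L_i=L_{i-1}KL_i'KL_{i-1}$. Let $R=K_D$ and $p=2+\max_ip(K,L_i)$.

Write $F=F_1\cup\dots\cup F_D$ with trivialising maps $\sigma_i$, and put $F_i^l=\sigma_i^{-1}(E_i^l)$. We show by induction on $i$ that $F_1^l\cup\dots\cup F_i^l$ is $(K,L_i)$-bounded. Consider a $K$-path in this set. By the induction hypothesis, the displacement between two consecutive visits to $F_i^l$ lies in $K_i\subseteq R$. It also lies in $\Sigma$, since that portion of the path can be shortened to length at most $p$. Hence $\sigma_i$ maps the visits to a $K_i$-path in $E_i^l$ with the same displacement, which therefore lies in $L_i'$. Including the initial and final portions, the total displacement lies in $L_i$. The case $i=D$ proves the lemma.
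\end{proof}

\begin{lemma}\label{lem:trivial}
In the setting of Section~\ref{sec:transversals}, let $R$ be a scale. Every compact $R$-bounded set $F$ is the union of $m+1$ compact $R$-trivial sets.
\end{lemma}

\begin{proof}
Let $F$ be $(R,L)$-bounded for a scale $L$. By Lemma~\ref{lem:paths}(1), being joined by an $R$-path in $F$ is a closed equivalence relation. Its quotient $\check F$ is compact and metrisable.

Choose a scale $V$ with $V^2\subseteq R$. Every point of $X$ has a neighbourhood $V\iota(W)$ with $W\subseteq S$ compact and $VLV$-separated. Points $v\iota(w)$ and $v'\iota(w')$ of $F\cap V\iota(W)$ are equivalent if and only if $w=w'$. So $\check F$ is a finite union of compact sets that embed in $S$, and $\dim\check F\le m$.

Each class lies in an open set $U\iota(W)$, where $U\ni e$ and $W$ are open and relatively compact and $R\ol U\times\ol W\to X$ is injective. Every compact subset of $U\iota(W)$ is $R$-trivial via $u\iota(w)\mapsto u$. The classes contained in $U\iota(W)$ form an open subset of $\check F$. Refine this open cover of $\check F$ by $m+1$ finite families of disjoint compact sets, and take preimages. No element of $R$ joins different pieces of the same family, so the union of each family is $R$-trivial.
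\end{proof}

\begin{theorem}\label{thm:rigid}
If a free action of a Lie group on a finite dimensional space has finite dynamic asymptotic dimension, then $\dad(G\act X)\le\asdim G$.
\end{theorem}

\begin{proof}
Assume $\asdim G<\infty$ and put $D=(m+1)(\dad(G\act X)+1)$. By Lemma~\ref{lem:trivial}, for every scale $R$ each compact set is a union of $D$ compact $R$-trivial sets. Apply Lemma~\ref{lem:gluing} with $\Sigma=G$.
\end{proof}

\section{Actions of amenable groups}\label{sec:amenable}

Say that a Lie group is of \emph{Euclidean type} if it is isomorphic to $\RR^a\times\ZZ^b\times N_0$ with $N_0$ compact. This includes compact Lie groups and compactly generated abelian Lie groups. The goal of this section is the following extension theorem.

\begin{theorem}\label{thm:extension}
Let $G$ be a Lie group with $\asdim G<\infty$, and let $N$ be a closed normal subgroup of Euclidean type. Suppose that every free action of $Q=G/N$ on a finite dimensional compact space has finite dynamic asymptotic dimension. Then $\dad(G\act X)\le\asdim G$ for every free action on a finite dimensional space.
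\end{theorem}

Fix such an action and a transversal, and let $\pi\colon G\to Q$ be the quotient map. Put $\Omega=[-1,1]^a\times\{-1,0,1\}^b\times N_0\subseteq N$. Let $V_\delta\subseteq G^0$ be the closed $\delta$-ball about $e$ for a right invariant Riemannian metric. We use the scales
\[
B_{\delta,M}=V_\delta\,\Omega^M\,V_\delta,\qquad 0<\delta\le1,\quad M\ge1 .
\]

\begin{lemma}\label{lem:packing}
Let $C\ni e$ be compact and symmetric. There is an integer $D(\delta,C)$ such that, for every $M$, the hypothesis of Proposition~\ref{prop:markers} holds with $B=B_{\delta,M}$, $R=B^4CB^4$ and $D=D(\delta,C)$. Moreover, $D(\delta,\{e\})$ can be chosen to be a constant $D_0$ independent of $\delta$.
\end{lemma}

\begin{proof}
Put $C_\delta=(V_\delta^8CV_\delta^8)^4$, and choose $\lambda$ such that $g\Omega g^{-1}\subseteq\Omega^\lambda$ for all $g\in C_1$. Moving factors from $N$ to the right gives $R^4\subseteq C_\delta\Omega^{32\lambda M}$. Cover $C_\delta$ by $r$ sets $V_\delta c_i$ with $c_i\in C_\delta$. Then $R^4\subseteq\bigcup_iV_\delta\Omega^{32\lambda^2M}c_i$.

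The box $\Omega^{32\lambda^2M}$ is the union of $r'$ sets $P$ with $PP^{-1}\subseteq\Omega^M$, where $r'$ depends only on $\lambda$ and $N$. Each set $V_\delta Pc_i$ contains at most one point of a $B$-separated set. So $D=rr'+1$ works. If $C=\{e\}$, then $C_\delta\subseteq V_{64\delta}$, and $r$ can be bounded independently of $\delta$ because the volume of $V_t$ is comparable to $t^{\dim G}$ for $0<t\le65$.
\end{proof}

\subsection{A substitute for the orbit space}

Consider the C*-algebra of bounded sequences in $C_b(X)$, modulo those that tend to zero uniformly on compact sets. Let $\cD$ consist of the classes $f=(f_j)$ with the following property: for every $\veps>0$ there is an identity neighbourhood $V\subseteq G$ such that
\begin{equation}\label{eq:D}
\limsup_j\ \sup_{g\in V\Omega^M,\ x\in A}|f_j(gx)-f_j(x)|\le\veps
\quad\text{for all $M$ and all compact $A\subseteq X$.}
\end{equation}
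This is a unital commutative C*-algebra, in general not separable. Since $N$ is normal, $\cD$ is invariant under the action $(g\cdot f)_j(x)=f_j(g^{-1}x)$. The action on $\cD$ is norm continuous and trivial on $N$, so it descends to $Q$.

Elements of $\cD$ can be produced by smoothing. Fix $\delta$ and a sequence $M_j\to\infty$. Let $\phi$ be a continuous probability density supported in $V_\delta$, and let $\theta_j$ be the normalised restriction of the Haar measure of $N$ to $\Omega^{M_j}$. The probability measure $\nu_j=\phi*\theta_j$ is supported in $B_{\delta,M_j}$. For $v\in G$ and $n\in N$, the total variation norm satisfies
\[
\|(vn)^{-1}\nu_j-\nu_j\|\le\|v^{-1}\phi-\phi\|_1+\sup_{u\in V_\delta}\|(u^{-1}n^{-1}u)\theta_j-\theta_j\| .
\]
The last term tends to zero uniformly for $n$ in compact sets. Hence for every bounded sequence $(u_j)$ in $C_c(X)$, the functions $(\nu_j*u_j)(x)=\int u_j(g^{-1}x)\,d\nu_j(g)$ define an element of $\cD$.

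\begin{proposition}\label{prop:Y}
There is a separable, unital, invariant subalgebra $C(Y)\subseteq\cD$ such that $Q\act Y$ is free and $\dim Y<(m+1)D_0$.
\end{proposition}

\begin{proof}
Let $(A_M)$ be an increasing sequence of compact sets whose interiors cover $X$. Put $n=(m+1)D_0$.

\smallskip\noindent\textbf{Step 1}. \emph{Given $f\in\cD^k$ and $\veps>0$, there is a finite partition of unity in $\cD$ of multiplicity at most $n$, such that $f$ oscillates by at most $6\veps$ on the non-vanishing set of each member.}

Choose a finite set $I\subseteq\mathbb C^k$ such that every value of every $f_j$ is at distance less than $\veps$ from $I$. By \eqref{eq:D}, there are $\delta$ and a slowly growing sequence $M_j\to\infty$ such that, for large $j$ and $B=B_{\delta,M_j}$,
\[
|f_j(gx)-f_j(x)|\le2\veps\qquad\text{for all } g\in B^4,\ x\in A_{M_j}.
\]
Fix such a $j$. Lemma~\ref{lem:packing} and Proposition~\ref{prop:markers} give compact $B^8$-separated sets $O_1,\dots,O_n$ such that the interiors of the $B^3\iota(O_c)$ cover $BA_{M_j}$. We may assume that $O_c$ is a disjoint union of compact sets $O_{c,z}$, $z\in I$, with $|f_j\circ\iota-z|<\veps$ on $O_{c,z}$. For fixed $c$, the compact sets $B^4\iota(O_{c,z})$ are pairwise disjoint.

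Choose $u_{c,z,j}\in C_c(X,[0,1])$ supported in $B^3\iota(O_{c,z})$, with sum $1$ on $BA_{M_j}$. The functions $\nu_j*u_{c,z,j}$ are supported in $B^4\iota(O_{c,z})$ and have sum $1$ on $A_{M_j}$. At every point of $A_{M_j}$ where such a function is non-zero, $|f_j-z|\le3\veps$. Their classes $h_{c,z}\in\cD$ therefore form the required partition of unity.

\smallskip\noindent\textbf{Step 2}. \emph{For $g\in G\setminus N$ there is a finite partition of unity $(h_c)$ in $\cD$ with $h_c\,(g^{-1}\cdot h_c)=0$ for all $c$.}

Choose $\delta$ with $g\notin V_{16\delta}N$, and put $C=\{e,g,g^{-1}\}$ and $M_j=j$. For $B=B_{\delta,j}$, there are compact $B^4CB^4$-separated sets $O_c$ such that the interiors of the $B^3\iota(O_c)$ cover $BA_j$. Their number $(m+1)D(\delta,C)$ does not depend on $j$. Suppose $gb\iota(s)=b'\iota(s')$ with $b,b'\in B^4$ and $s,s'\in O_c$. Then $s=s'$ by separation, so freeness gives $g=b'b^{-1}\in V_{16\delta}N$, which is false. Thus $B^4\iota(O_c)$ is disjoint from its translate by $g$. Smoothing a partition of unity as in Step 1 gives the $h_c$.

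\smallskip\noindent\textbf{Step 3}. By norm continuity, the functions from Step 2 show that no element of $Q$ near $\pi(g)$ has a fixed point in the spectrum of any invariant unital subalgebra containing them. As $Q\setminus\{e\}$ is Lindel\"of, there is a separable, unital, invariant subalgebra $\cD_1$ on whose spectrum $Q$ acts freely. Given $\cD_i$, enlarge it to a separable invariant subalgebra $\cD_{i+1}$ containing partitions of unity as in Step 1, for all rational $\veps>0$ and all tuples from a countable dense subset of $\cD_i$. Let $C(Y)$ be the closure of $\bigcup_i\cD_i$. Then $Q\act Y$ is free, and every finite open cover of $Y$ has an open refinement of multiplicity at most $n$.
\end{proof}

\subsection{Proof of the extension theorem}

\begin{proof}[Proof of Theorem~\ref{thm:extension}]
Put $d=\asdim G$ and $d'=\dad(Q\act Y)$, which is finite by hypothesis. Fix a scale $K\subseteq G$ and a compact set $A\subseteq X$. Choose $u_0,\dots,u_{d'}\in C(Y,[0,1])$ with $\max_lu_l=1$ and with $(\pi(K),L)$-bounded supports, where $L\subseteq Q$ is open and relatively compact. Lift $u_l$ to a real sequence $(u_{l,j})_j$. For large $j$, the compact sets
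\[
F_{l,j}=\{x\in A\mid u_{l,j}(x)\ge1/2\},\qquad 0\le l\le d',
\]
cover $A$. Choose a compact symmetric set $C\ni e$ in $G$ with $L\subseteq\pi(C)$, and put $\Sigma=CN$. Let $R$ and $p$ be given by Lemma~\ref{lem:gluing} for $K$ and $D=(m+1)D(1,C)$. We verify the two hypotheses of that lemma for $F_{l,j}$.

First, for large $j$, all $K$-paths in $F_{l,j}$ of length at most $p$ have displacement in $\Sigma$. Otherwise there are paths $(x_j;g_{0,j},\dots,g_{p,j})$ in $F_{l,j}$ with $\pi(g_{p,j})\notin L$, for all $j$ in some member of a free ultrafilter $\omega$. Put $g_i=\lim_\omega g_{i,j}$, and let $y\in Y$ be the character $f\mapsto\lim_\omega f_j(x_j)$. By \eqref{eq:D},
\[
u_l(\pi(g_i)y)=\lim_\omega u_{l,j}(g_ix_j)=\lim_\omega u_{l,j}(g_{i,j}x_j)\ge1/2 .
\]
This is a $\pi(K)$-path in $\supp u_l$ with displacement outside $L$, a contradiction.

Second, choose $M$ with $R\cap\Sigma\subseteq C\Omega^M$, and put $B=B_{1,M}$. By Lemma~\ref{lem:packing} and Proposition~\ref{prop:markers}, $A$ is covered by $D$ sets $B^3\iota(O_c)$ with $O_c$ compact and $B^4CB^4$-separated. The map $b\iota(s)\mapsto b$ shows that each of them is $BCB$-trivial, hence $(R\cap\Sigma)$-trivial.

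So for large $j$, each $F_{l,j}$ is a union of $d+1$ compact $K$-bounded sets. Hence $\dad(G\act X)<(d'+1)(d+1)$, and Theorem~\ref{thm:rigid} completes the proof.
\end{proof}

\begin{corollary}\label{cor:amenable}
Let $G\in\cP$, and suppose that $G^0$ is compact modulo its solvable radical. Then $\dad(G\act X)\le\asdim G$ for every free action on a finite dimensional space.
\end{corollary}

\begin{proof}
The group $G$ has a finite series of closed normal subgroups with quotients of Euclidean type. It consists of the closed derived series of the radical, then $G^0$, then the preimages of the derived series of a polycyclic normal subgroup of finite index in $G/G^0$, and finally $G$. Induct on the length of such a series, using Theorem~\ref{thm:extension}. The case of the trivial group is obvious.
\end{proof}

\section{Amenable actions of general Lie groups}\label{sec:general}

\subsection{Measures on projective space}

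Let $V$ be a real vector space of dimension $n$, and let $H\le\mathrm{SL}(V)$ be closed, connected, non-compact and irreducible. For $1\le k\le n$ and $r\ge1$, let $W_{k,r}$ be the complement of the set of $H$-fixed points in $\PP(\Sym^r\Lambda^kV)$.

\begin{proposition}\label{prop:strata}
Every non-empty closed invariant set $C\subseteq\Prob(\PP V)$ has a non-empty, relatively open, invariant subset that admits a continuous equivariant map to some $W_{k,r}$.
\end{proposition}

\begin{proof}
We use the following fact: if $\nu_j\to\nu$, and closed sets $F_j$ eventually lie in each neighbourhood of a closed set $F$, then $\limsup\nu_j(F_j)\le\nu(F)$. It shows that
\[
\tau_k(\nu)=\max\{\nu(\PP E)\mid E\le V,\ \dim E=k\}
\]
is attained and is upper semicontinuous in $\nu$. It is invariant, and $\tau_0=0$, $\tau_n=1$. Let $k$ be minimal such that $c=\inf_C\tau_k>0$. Then $C_1=\{\nu\in C\mid\tau_{k-1}(\nu)<c/2\}$ is non-empty, relatively open and invariant.

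\smallskip\noindent\textbf{Case $k=n$}. Every proper subspace has mass less than $1/2$ for each $\nu\in C_1$. Furstenberg's argument shows that $H\act C_1$ is proper. Indeed, suppose $\nu_j\to\nu$ and $h_j\nu_j\to\nu'$ in $C_1$, with $h_j\to\infty$. We may assume that $h_j/\|h_j\|$ tends to a non-zero singular matrix $T$. Choose a compact set $F\subseteq\PP V\setminus\PP(\ker T)$ with $\nu(F^\circ)>1/2$. The sets $h_jF$ eventually lie in each neighbourhood of $\PP(TV)$. Hence $\nu'(\PP(TV))\ge\limsup\nu_j(F)>1/2$, a contradiction.

By properness there is a continuous function $\chi\ge0$ on $C_1$ that is non-zero somewhere on each orbit, and whose support meets the saturation of each compact set in a compact set. Fix a positive definite $\xi\in\Sym^2V$. Using a left Haar measure, $\nu\mapsto\int_H\chi(h^{-1}\nu)\,h\xi\,dh$ is a continuous equivariant map into the positive definite tensors. The line through such a tensor has compact stabiliser in $\mathrm{SL}(V)$. So we obtain a map $C_1\to W_{1,2}$.

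\smallskip\noindent\textbf{Case $k<n$}. Put $c'=\inf_{C_1}\tau_k\ge c$ and $C_2=\{\nu\in C_1\mid\tau_k(\nu)<3c'/2\}$. For $\nu\in C_2$, let $\cW(\nu)$ be the non-empty set of $k$-dimensional subspaces of mass at least $c'$.

Suppose $\nu_j\to\nu$ in $C_2$. Every limit of subspaces $E_j\in\cW(\nu_j)$ belongs to $\cW(\nu)$. Moreover, two sequences $E_j\ne E_j'$ in $\cW(\nu_j)$ cannot have the same limit $E$. For otherwise
\[
\nu(\PP E)\ge\limsup\nu_j(\PP E_j\cup\PP E_j')\ge2c'-c/2\ge3c'/2 .
\]
By compactness of the Grassmannian, it follows that $\cW(\nu)$ is finite and that its cardinality is upper semicontinuous. The subset $C_3\subseteq C_2$ on which the cardinality takes its least value $r$ is thus non-empty, relatively open and invariant. The same two observations show that $\cW$ is continuous on $C_3$.

Send $\nu\in C_3$ to the line spanned by the product, in $\Sym^r\Lambda^kV$, of Pl\"ucker vectors of the members of $\cW(\nu)$. This map is continuous and equivariant. If such a line were fixed, then $H$ would permute $\cW(\nu)$, by unique factorisation of polynomials. Being connected, $H$ would preserve each member, contradicting irreducibility.
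\end{proof}

\subsection{Induction on the dimension}

We use three facts about semialgebraic sets \cite[Chapters 3, 4 and 6]{vdD98}. Such a set has finitely many connected components. Every semialgebraic equivalence relation has a semialgebraic choice of representatives. A semialgebraic map on a non-empty set $E$ is continuous near each point outside a closed semialgebraic subset of dimension less than $\dim E$.

\begin{theorem}\label{thm:dad}
Let $G$ be a closed subgroup of a group in $\cP$. Every free amenable action of $G$ on a finite dimensional space $X$ satisfies $\dad(G\act X)\le\asdim G$.
\end{theorem}

\begin{proof}
We first treat $G\in\cP$, by induction on $\dim G$. Put $d=\asdim G$ and let $\mathfrak r$ be the radical of $\mathfrak g$. By Corollary~\ref{cor:amenable}, we may assume that $\mathfrak g/\mathfrak r$ has a simple ideal $V$ of non-compact type. The elements of $G$ that act on $\mathfrak g/\mathfrak r$ by inner automorphisms form an open subgroup of finite index. By Proposition~\ref{prop:perm}(d) and Theorem~\ref{thm:rigid}, we may replace $G$ by this subgroup. There is then a surjection $\rho\colon G\to H=\mathrm{Aut}(V)^0$. The group $H\le\mathrm{SL}(V)$ is closed, connected, non-compact, irreducible and semialgebraic. Let $G$ act on $H$-spaces through $\rho$, and let $W$ be one of the manifolds $W_{k,r}$.

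\smallskip\noindent\textbf{Step 1}. \emph{For $w\in W$ we have $\dad(G\act X\times G/G_w)\le d$.}

The stabiliser $H_w$ is a proper semialgebraic subgroup of $H$. It therefore has finitely many components, and $G_w=\rho^{-1}(H_w)$ has dimension less than $\dim G$. There are exact sequences of groups
\[
\pi_1(H)\to\pi_1(H/H_w)\to\pi_0(H_w),\qquad
\pi_1(H/H_w)\to\pi_0(G_w)\to\pi_0(G).
\]
The group $\pi_1(H)$ is finitely generated abelian, and virtually polycyclic groups are closed under subgroups, quotients and extensions. So $G_w\in\cP$. Its action on $X$ is free and amenable, and the induction hypothesis gives $\dad(G_w\act X)\le\asdim G_w\le d$. Now apply Proposition~\ref{prop:perm}(c).

\smallskip\noindent\textbf{Step 2}. \emph{We have $\dad(G\act X\times W)\le d$.}

The manifold $W$ and the $H$-action on it are semialgebraic. Choosing orbit representatives gives a semialgebraic map $q$ from $W$ to a Euclidean space whose non-empty fibres are the orbits. Put $W_0=W$. Let $W_{i+1}$ be the set of points of $W_i$ having no relative neighbourhood on which $q|_{W_i}$ is continuous. These sets are closed, invariant and semialgebraic. Their dimensions decrease strictly, so they are eventually empty.

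The map $q$ is continuous on the locally compact space $W_i\setminus W_{i+1}$. The orbits in this space are therefore closed in it, and hence homeomorphic to homogeneous spaces $G/G_w$. By Step 1 and Proposition~\ref{prop:perm}(e), the action on $X\times(W_i\setminus W_{i+1})$ has finite dynamic asymptotic dimension. By Proposition~\ref{prop:perm}(b), so does the action on $X\times W$. This action is free and $X\times W$ is finite dimensional, so Theorem~\ref{thm:rigid} gives the bound $d$.

\smallskip\noindent\textbf{Step 3}. Consider the open invariant sets $U\subseteq\Prob(\PP V)$ with $\dad(G\act X\times U)\le d$. The definition of $\dad$ involves only compact subsets, so this family is closed under unions of chains. Let $U$ be a maximal member. If its complement were non-empty, Proposition~\ref{prop:strata} would provide a non-empty, relatively open, invariant subset $U'$ of the complement that maps equivariantly to some $W_{k,r}$. By Step 2 and Proposition~\ref{prop:perm}(a) and (b), the open set $U\cup U'$ would belong to the family. Hence $U=\Prob(\PP V)$. Since $G\act X$ is amenable, Proposition~\ref{prop:perm}(f) gives $\dad(G\act X)\le d$. This completes the induction.

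\smallskip
Finally, let $G$ be closed in $G'\in\cP$. The induced action $G'\act G'\times_GX$ is free and amenable. The induced space is a bundle over $G'/G$ with fibre $X$, so it is finite dimensional. Intersecting covers with the fibre $X$ shows that $\dad(G\act X)\le\dad(G'\act G'\times_GX)<\infty$. Theorem~\ref{thm:rigid} finishes the proof.
\end{proof}

\section{Nuclear dimension estimates from dynamic asymptotic dimension}\label{sec:nuclear}

\subsection{Towers and their boundaries}

Let $\cS$ be any principal \'etale groupoid whose unit space $S$ has finite dimension $m$. We say that $\sigma$-compact saturated sets $\Xi_1,\dots,\Xi_m\subseteq S$ are in \emph{general position} if $\dim\bigcap_{c\in J}\Xi_c\le m-|J|$ for all $J\subseteq\{1,\dots,m\}$. The empty intersection is $S$.

\begin{lemma}\label{lem:boundaries}
Let $\Xi_1,\dots,\Xi_m$ be in general position. Let $C\subseteq W\subseteq S$ with $C$ compact and $W$ open, and let $F_c\subseteq W\cap\Xi_c$ be closed in $W$. Then there are a relatively compact open set $V$ with $C\subseteq V\subseteq\ol V\subseteq W$ and compact sets $P_c\subseteq W\setminus F_c$ such that $\partial V\subseteq P_1\cup\dots\cup P_m$ and the sets $\Xi_c\cup[P_c]$ are in general position.
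\end{lemma}

\begin{proof}
By Lemma~\ref{lem:generic}, there is an open set $V_0\supseteq C$ with compact closure in $W$ whose boundary misses $\bigcap_c\Xi_c$. So $\partial V_0$ is a union of compact sets $C_c\subseteq W\setminus F_c$, $1\le c\le m$.

For $c=1,\dots,m$ in turn, choose an open set $V_c\supseteq C_c$ with compact closure in $W\setminus F_c$. By Lemma~\ref{lem:generic}, we can arrange that $P_c=\partial V_c$ meets $\bigcap_{c'\in J}\Xi_{c'}$ in dimension at most $m-|J|-1$ for every $J\not\ni c$. Then replace $\Xi_c$ by $\Xi_c\cup[P_c]$. This preserves general position, since the $\Xi_{c'}$ are saturated. The set $V=V_0\cup\dots\cup V_m$ contains $\partial V_0$, so its boundary lies in $\bigcup_cP_c$.
\end{proof}

A \emph{tower} $(W,\Gamma)$ consists of an open set $W\subseteq S$ and a finite set $\Gamma$ of maps $\gamma\colon W\to S$ given by open bisections. We require that the images are pairwise disjoint and that $\Gamma$ contains the inclusion. The sets $\Gamma w$, $w\in W$, are its \emph{fibres}. The formula $(h\otimes T)(\gamma w,\gamma'w)=h(w)T_{\gamma,\gamma'}$ defines a *-homomorphism $C_0(W)\otimes M_\Gamma\to\Cred(\cS)$. We identify $h\in C_0(W)$ with $h\otimes1\in C_0(S)$. For $w\in W$, the map
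\[
\Cred(\cS)\to M_\Gamma,\qquad a\mapsto a[w]=(a(\gamma w,\gamma'w))_{\gamma,\gamma'},
\]
is a compression of a regular representation, hence a completely positive contraction. The tower is \emph{adapted} to a subgroupoid $\cH$ if every $\cH$-class that meets a fibre is contained in that fibre.

\subsection{The estimate}

\begin{theorem}\label{thm:additive}
Suppose that for every compact $\mathcal K\subseteq\cS$ and every $\veps>0$ there are continuous functions $\varphi_0,\dots,\varphi_d\colon S\to[0,1]$ and compact subgroupoids $\cH_0,\dots,\cH_d$ such that, for all $(t,s)\in\mathcal K$,
\[
\Big|1-\sum_l\varphi_l(t)\varphi_l(s)\Big|\le\veps,
\qquad\text{and}\qquad
\varphi_l(t)\varphi_l(s)\ne0\ \Rightarrow\ (t,s)\in\cH_l .
\]
Then $\dimnuc\Cred(\cS)\le d+m$.
\end{theorem}

\begin{proof}
Let $\mathcal F\subseteq C_c(\cS)$ be finite and $\veps>0$. Apply the hypothesis to a compact set containing the supports of the elements of $\mathcal F$. For $a\in\mathcal F$, the function $a_l=\varphi_la\varphi_l$ vanishes off $\cH_l$, and
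\begin{equation}\label{eq:first}
\Big\|a-\sum_la_l\Big\|\le\veps\|a\|_I ,
\end{equation}
where $\|\cdot\|_I$ is the $I$-norm. Let $T_l$ be the unit space of $\cH_l$.

\smallskip\noindent\textbf{Step 1}. \emph{Each $\cH_l$-class is a fibre of a tower $(W,\Gamma)$ that is adapted to $\cH_l$ and satisfies $\|a_l[w]-a_l[w']\|\le\veps$ for all $w,w'\in W$ and $a\in\mathcal F$.}

The class is finite, so it is the fibre over a point $w_0$ of some tower. Suppose $w_i\to w_0$ and $(t_i,\gamma w_i)\in\cH_l$. By compactness, a subsequence converges in $\cS$ to an element $(\gamma'w_0,\gamma w_0)$. Since bisections are open, $t_i=\gamma'w_i$ eventually along this subsequence. Thus the tower becomes adapted once $W$ is small enough. Continuity of $w\mapsto a_l[w]$ gives the estimate after shrinking $W$ further.

We call these the towers of \emph{type $l$}. A class that meets such a tower has at most $|\Gamma|$ elements. So the union $T_l^k$ of the classes with at least $k$ elements is closed, and it is empty for large $k$.

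\smallskip\noindent\textbf{Step 2}. We construct a finite list of towers $(W_\alpha,\Gamma_\alpha)$, each of some type. With each come a compact set $E_\alpha\subseteq W_\alpha$, an open set $V_\alpha$ with $\ol{V_\alpha}\subseteq E_\alpha^\circ$, and compact sets $P_{\alpha,1},\dots,P_{\alpha,m}\subseteq E_\alpha^\circ$ covering $\partial V_\alpha$. They will have the following properties.
\begin{enumerate}
\item[(a)] The sets $\Gamma_\alpha V_\alpha$ of type $l$ cover $T_l$.
\item[(b)] If $\beta<\alpha$ have the same type and $w\in E_\alpha$, then $\Gamma_\alpha w$ is disjoint from $\Gamma_\beta E_\beta$ or contained in a fibre of the tower $\beta$.
\item[(c)] For each $c$, the sets $\Gamma_\alpha P_{\alpha,c}$, taken over all $\alpha$ of all types, are pairwise disjoint.
\end{enumerate}
Throughout, we keep the sets $\Xi_c=\bigcup_\beta[P_{\beta,c}]$ in general position, the union being over the towers constructed so far.

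We treat the types one after another, and for each $l$ we cover $T_l^k$ by downward induction on $k$. Suppose $T_l^{k+1}$ is already covered by sets $\Gamma_\beta V_\beta$ of type $l$. The part $T'$ of $T_l^k$ not covered by such sets is a compact union of classes with exactly $k$ elements. Cover it by finitely many towers $(W_\alpha,\Gamma_\alpha)$ of type $l$ with $|\Gamma_\alpha|=k$. Any fibre of these towers that meets $T'$ is a class contained in $T'$. So there are compact sets $C_\alpha\subseteq W_\alpha\cap T'$ such that the $\Gamma_\alpha C_\alpha$ cover $T'$. We append these towers to the list one at a time, as follows.

Let $w\in C_\alpha$, and let $\beta<\alpha$ be of type $l$. If the class $\Gamma_\alpha w$ misses the compact set $\Gamma_\beta E_\beta$, then so do all nearby fibres. Otherwise it is contained in a fibre of $\beta$, by adaptedness. Then so is each nearby fibre, because two open bisections through the same element of $\cS$ agree near that element. Hence (b) holds for some compact neighbourhood $E_\alpha\subseteq W_\alpha$ of $C_\alpha$. Now apply Lemma~\ref{lem:boundaries} to $C_\alpha\subseteq E_\alpha^\circ$ and the sets
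\[
F_c=\Big\{w\in E_\alpha^\circ\ \Big|\ \Gamma_\alpha w\cap\bigcup_{\beta<\alpha}\Gamma_\beta P_{\beta,c}\ne\emptyset\Big\}\subseteq\Xi_c .
\]
This gives $V_\alpha\supseteq C_\alpha$ and the sets $P_{\alpha,c}$, and it preserves (c) and general position. At the end of the induction, (a) holds.

\smallskip\noindent\textbf{Step 3}. By (c), there are open sets $U_{\alpha,c}$ with $P_{\alpha,c}\subseteq U_{\alpha,c}\subseteq E_\alpha$ such that, for each $c\ge1$, the sets $\Gamma_\alpha U_{\alpha,c}$ are pairwise disjoint. Put $U_{\alpha,0}=V_\alpha$. The sets $U_{\alpha,0},\dots,U_{\alpha,m}$ cover $\ol{V_\alpha}$. Choose non-negative $b_{\alpha,c}\in C_c(U_{\alpha,c})$ whose sum $b_\alpha=\sum_cb_{\alpha,c}$ is at most $1$ and equals $1$ on $\ol{V_\alpha}$. Regard these as functions on $S$ that are constant on the fibres of $\alpha$, and put
\[
h_{\alpha,c}=b_{\alpha,c}\prod_{\beta<\alpha\text{ of the same type}}(1-b_\beta),\qquad 0\le c\le m .
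\]
By (b), $h_{\alpha,c}$ is constant on the fibres of $\alpha$, so it comes from an element of $C_c(W_\alpha)$. The sum of all $h_{\alpha,c}$ of type $l$ telescopes to $1-\prod_\alpha(1-b_\alpha)$, the product being over the towers of type $l$. By (a), this equals $1$ on $T_l$.

Sort the pairs $(\alpha,c)$ into $d+1+m$ colours. There is one colour for each $l$, consisting of the pairs $(\alpha,0)$ with $\alpha$ of type $l$. There is one further colour for each $c\ge1$, consisting of all pairs $(\alpha,c)$. Functions of the same colour are orthogonal. For $c\ge1$ this follows from the choice of $U_{\alpha,c}$. For $c=0$ it holds because $b_\beta=1$ wherever $h_{\beta,0}\ne0$.

\smallskip\noindent\textbf{Step 4}. Pick $w_\alpha\in W_\alpha$, and let $l(\alpha)$ be the type of $\alpha$. Put $F=\bigoplus_{\alpha,c}M_{\Gamma_\alpha}$ and define
\[
\Phi(a)=\big((\varphi_{l(\alpha)}a\varphi_{l(\alpha)})[w_\alpha]\big)_{\alpha,c},
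\qquad
\Psi\big((T_{\alpha,c})\big)=\sum_{\alpha,c}h_{\alpha,c}\otimes T_{\alpha,c}.
\]
Then $\Phi\colon\Cred(\cS)\to F$ is a completely positive contraction. By Step 3, $\Psi$ is a completely positive order zero contraction on each of the $d+m+1$ colours.

Let $a\in\mathcal F$ and $l=l(\alpha)$. By adaptedness, $h_{\alpha,c}a_l$ is the image of the function $w\mapsto h_{\alpha,c}(w)a_l[w]$ in $C_0(W_\alpha)\otimes M_{\Gamma_\alpha}$. By Step 1, it differs from $h_{\alpha,c}\otimes a_l[w_\alpha]$ by at most $\veps$. These differences are mutually orthogonal within each colour. Since $\sum_{\alpha,c}h_{\alpha,c}a_{l(\alpha)}=\sum_la_l$, we conclude from \eqref{eq:first} that
\[
\|a-\Psi(\Phi(a))\|\le\veps\|a\|_I+(d+m+1)\veps .\qedhere
\]
\end{proof}

\begin{remark}
If $S$ is compact and $\cS$ has dynamic asymptotic dimension $d$ in the sense of \cite{GWY17}, then the hypothesis is supplied by \cite[Proposition 7.1]{GWY17}.
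\end{remark}

\begin{corollary}\label{cor:estimate}
Every free action of a Lie group on a finite dimensional space satisfies
\[
\dimnuc(C_0(X)\rtimes_{\mathrm{red}}G)\le\dad(G\act X)+\dim X-\dim G .
\]
\end{corollary}

\begin{proof}
Assume $d=\dad(G\act X)<\infty$. By Morita invariance, it suffices to check the hypothesis of Theorem~\ref{thm:additive} for the groupoid \eqref{eq:groupoid}. A compact set $\mathcal K\subseteq\cS$ lies in $T\times K\times T$ for a compact $T\subseteq S$ and a scale $K$. Let $f=(f_0,\dots,f_d)$ be given by Lemma~\ref{lem:functions} for $K$, $\iota(T)$ and $\eta>0$. Using the Euclidean norm, put $\varphi=(f/\max(1,|f|))\circ\iota$. The projection onto the unit ball is $1$-Lipschitz, and $|\varphi|=1$ on $T$. So for $(t,g,s)\in\mathcal K$,
\[
|1-\langle\varphi(t),\varphi(s)\rangle|=\tfrac12|\varphi(t)-\varphi(s)|^2\le\tfrac12(d+1)\eta^2 .
\]
Let $\cH_l$ consist of those $(t,g,s)\in\cS$ with $s,t\in T$ for which $g$ is the displacement of a $K$-path in $\supp f_l$ starting at $\iota(s)$. This subgroupoid is compact by Lemma~\ref{lem:paths}(1), and it has the required property.
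\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:general} and~\ref{thm:main}]
The upper bounds in Theorem~\ref{thm:general} follow from Theorem~\ref{thm:dad} and Corollary~\ref{cor:estimate}. If $X$ is compact, pulling covers back along an orbit map gives $\asdim G\le\dad(G\act X)$. Theorem~\ref{thm:main} is vacuous if $\dim X=\infty$. Otherwise it follows from Theorem~\ref{thm:general} and \eqref{eq:asdim}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:iff}]
Amenability implies finite nuclear dimension by Theorem~\ref{thm:main}, and finite nuclear dimension implies nuclearity. If the reduced crossed product is nuclear, then so is $\Cred(\cS)$. An \'etale groupoid with nuclear reduced C*-algebra is amenable \cite{ADR00}. So $\cS$ is amenable, and hence so is the equivalent groupoid $G\ltimes X$.
\end{proof}

\section{C*-algebras associated with point sets}\label{sec:points}

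We use the terminology of \cite[Section 7]{EFR23}. A Delone set $\Lambda\subseteq G$ has a compact hull $\Omega(\Lambda)$, and it is aperiodic if $G$ acts freely on the hull. Restricting the transformation groupoid to the point sets containing $e$ gives an \'etale groupoid $\mathcal G(\Lambda)$ with compact unit space, whose C*-algebra is denoted by $C^*(\Lambda)$. The following result extends \cite[Theorem 7.4]{EFR23} beyond polynomial growth and gives an explicit bound.

\begin{theorem}
Let $\Lambda$ be an aperiodic Delone set of finite local complexity in a non-compact connected Lie group $G$. Assume that $G\act\Omega(\Lambda)$ is amenable, as is the case if $G$ is amenable. Then $\dimnuc C^*(\Lambda)\le\dim(G/G_c)$. If $\Lambda$ is also repetitive, then $C^*(\Lambda)$ is classifiable.
\end{theorem}

\begin{proof}
By \cite[Corollary 7.2 and Lemma 7.3]{EFR23}, which make no growth assumption, $\dim\Omega(\Lambda)\le\dim G$ and $C^*(\Lambda)$ is stably isomorphic to $C(\Omega(\Lambda))\rtimes G$. Theorem~\ref{thm:main} gives the estimate.

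The groupoid $\mathcal G(\Lambda)$ is infinite, principal and amenable, and it is minimal if $\Lambda$ is repetitive. In that case the separable unital algebra $C^*(\Lambda)$ is infinite dimensional, simple by \cite{BCFS14}, and in the UCT class by \cite{Tu99}.
\end{proof}

Since $\mathcal G(\Lambda)$ is ample, the last assertion overlaps with recent work on minimal ample groupoids \cite{ET26}. The dimension estimate does not require minimality.

\end{document}
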